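\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{D}[Th]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Av}{\mathbb E}
\newcommand{\LE}{{\cal LE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\title{A Characterization of Metric Spaces with Linear Lipschitz Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We characterize the metric spaces $M$ in which the Lipschitz functions on
every subset can be extended to $M$ by a bounded linear operator. This happens
exactly when $M$ has, at every scale, a random partition that rarely separates
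two close points. We show that such partitions can always be upgraded to padded
ones. Linear extension inside $M$ therefore implies linear extension, with a
uniform bound, from every subset of $M$ to every metric space containing that
subset. The property is invariant under quasisymmetric maps and is preserved by
finite unions and finite products. For products the extension constant obeys a
quadratic bound, and the exponent two is optimal. We also prove a converse to
the Brudnyi--Brudnyi theorem on spaces of pointwise homogeneous type.
\end{abstract}

\tableofcontents

\section{Introduction}

{\bf A.} A real Lipschitz function on a subset of a metric space always has an
extension with the same Lipschitz constant. In general the extension cannot be
made to depend linearly on the function. A.~Brudnyi and Yu.~Brudnyi [BB1] began
a systematic study of the spaces in which it can.

Let $S$ be a nonempty subset of a metric space $X$, and let $Lip(S)$ be the
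space of real Lipschitz functions on $S$ with its usual seminorm
$|\cdot|_{Lip(S)}$. Write $Ext(S,X)$ for the set of bounded linear operators
$E:Lip(S)\to Lip(X)$ with $Ef|_S=f$, and put
$$
\lambda(S,X):=\inf\{\|E\|:\ E\in Ext(S,X)\},\qquad \inf\emptyset:=\infty .
$$

\begin{D}
A metric space $M$ has the linear extension property, written $M\in\LE$, if
$Ext(S,M)\neq\emptyset$ for all $S\subset M$. Its extension constant is
$\lambda(M):=\sup_{S\subset M}\lambda(S,M)$.
\end{D}

The paper [BB1] gives a long list of spaces with $\LE$, a general sufficient
condition, and a surface of bounded geometry without $\LE$. It leaves open the
basic question of {\em which} spaces have the property. We answer this question
for arbitrary metric spaces.

The answer is that $M\in\LE$ if and only if $M$ can be partitioned at random,
at every scale, so that two points much closer than that scale usually fall
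into the same block. It is known that good random partitions produce extension
operators. Our results go in the opposite direction, in two steps.
\begin{itemize}
\item Extension operators produce random partitions that rarely separate any
given {\em pair} of close points.
\item Partitions of this kind, taken at two different scales, produce a random
partition that often keeps an entire {\em ball} in one block.
\end{itemize}
The second step needs no assumption on dimension or on the number of points in
a ball. It shows that $\LE$, which refers only to subsets of $M$, already
forces extension to all ambient spaces.

Two problems of [BB1, Section 4] are settled as a result. There is no space
with $\LE$ and $\lambda(M)=\infty$, and a product of two spaces with finite
$\lambda$ has finite $\lambda$. The bound for products is quadratic in the
constants of the factors, and we construct examples showing that no smaller
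power suffices. We also show that the sufficient condition of [BB1] becomes
necessary for separable spaces after multiplication by a line.

\medskip\noindent
{\bf B.} Johnson, Lindenstrauss and Schechtman [JLS] constructed extension
operators for finite sets and finite-dimensional normed spaces. Lang and
Schlichenmaier [LS] treated spaces of finite Nagata dimension. Lee and Naor
[LN1] showed that padded random partitions of a space give extension to every
ambient space. The weaker separating partitions, introduced by Bartal [Ba],
give extension inside the space; see [LN1], [LN2], [N]. Thus the two upper
bounds for extension constants in Theorem \ref{ineq} are known. We include
short proofs, since we need a variant of the construction.

Finite Nagata dimension implies the existence of padded partitions [NS].
Aliaga and Medina [AM] recently found a space of infinite Nagata dimension that
has separating partitions. So Nagata dimension does not characterize $\LE$.
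Extension to all ambient spaces was studied in [BB2] and [BB3] under the name
of the universal extension property. It was established there for products of
hyperbolic spaces of bounded geometry and for spaces of homogeneous type.

Lower bounds have been proved for particular spaces, among them cubes,
Euclidean nets and expanders [JL], [MN], [NR]. Those arguments use the fact
that Lipschitz functions on a separated set detect the $l_1$ norm of a measure,
and we use the same fact. As far as we know, the general converse statements
and the passage from separating to padded partitions are new.

\medskip\noindent
{\bf C.} The results are stated in Section 2. Section 3 contains examples and
Section 4 lists the questions we leave open. The proofs occupy Sections 5--8.

\medskip\noindent
{\bf Notations.} We write $B[x,r]$ for a closed ball, $B_r(x)$ for an open
ball, and $\|\cdot\|$ for the $l_1$ norm of a vector. For $1\le p\le\infty$,
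$\oplus_p\{M_i\}$ is the product with the $l_p$ combination of the metrics. All
the invariants of a metric space used below are taken to be at least $1$. When
an invariant is defined by an infimum, we argue with an arbitrary larger number
and pass to the limit without comment. For $j\in\Z$, let $\chi_j$ be the
function on $(0,\infty)$ that equals $1$ at $2^j$, vanishes outside
$(2^{j-1},2^{j+1})$, and is affine on $[2^{j-1},2^j]$ and on $[2^j,2^{j+1}]$.
Then $\sum_j\chi_j=1$ and $|\chi_j|_{Lip}=2^{1-j}$.

\section{Formulation of the Main Results}

A random partition of a finite metric space is {\em $R$-bounded} if all its
blocks have diameter at most $R$. It {\em separates} two points when they lie
in different blocks.

\begin{D}\label{moduli}
Each of the following moduli of $M$ is the infimum of the numbers $c\ge1$ such
that, for every finite $F\subset M$ and every $r>0$, the set $F$ has a random
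partition of the indicated kind.
\begin{itemize}
\item[(a)] The separation modulus $\sigma(M)$. The partition is $r$-bounded and
separates any $x,y\in F$ with probability at most $c\,d(x,y)/r$.
\item[(b)] The weak separation modulus $\kappa(M)$. The partition is
$cr$-bounded and separates any $x,y\in F$ with $d(x,y)\le r$ with probability
at most $1/4$.
\item[(c)] The padding modulus $\pi(M)$. The partition is $cr$-bounded, and for
every $x\in F$ the set $F\cap B[x,r]$ lies in one block with probability at
least $1/2$.
\end{itemize}
\end{D}

\begin{D}
The universal extension constant $\lambda^*(M)$ is the supremum of
$\lambda(S,X)$ over all $S\subset M$ and all metric spaces $X$ containing $S$
isometrically.
\end{D}

Our main result is the following.

\begin{Th}\label{main}
For every metric space $M$ the following conditions are equivalent:
$$
M\in\LE;\quad \lambda(M)<\infty;\quad \lambda^*(M)<\infty;\quad
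\kappa(M)<\infty;\quad \sigma(M)<\infty;\quad \pi(M)<\infty .
$$
\end{Th}

The five invariants are in fact polynomially related.

\begin{Th}\label{ineq}
There is a numerical constant $C_0$ such that, for every metric space $M$,
\begin{gather}
\sigma(M)\le 44\,\lambda(M)^2,\label{i1}\\
\kappa(M)\le4\,\sigma(M),\qquad \pi(M)\le 8\,\kappa(M)^2,\label{i2}\\
\lambda(M)\le 240\,\sigma(M),\qquad
\lambda(M)\le\lambda^*(M)\le C_0\,\pi(M).\label{i3}
\end{gather}
In particular $\pi(M)\le128\,\sigma(M)^2$, and $\lambda^*(M)\le C\lambda(M)^4$
with a numerical constant $C$.
\end{Th}

The exponents in $\sigma\le44\lambda^2$, $\pi\le128\sigma^2$ and
$\lambda\le240\sigma$ cannot be improved; see Section 3.1.

Recall that a bijection $\phi:(M,d)\to(M',d')$ is {\em quasisymmetric} if there
is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$
d(x,y)\le t\,d(x,z)\ \Longrightarrow\
d'(\phi x,\phi y)\le\eta(t)\,d'(\phi x,\phi z).
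$$
The inverse of such a map is again quasisymmetric.

\begin{Cor}\label{stab}
(a) A metric space that is a finite union of subspaces with $\LE$ has $\LE$.

(b) The property $\LE$ is invariant under quasisymmetric bijections.
\end{Cor}

Part (b) applies to the identity map $(M,d)\to(M,d^\alpha)$, $0<\alpha<1$. So
linear extension from all subsets is possible for H\"older functions of one
exponent if and only if it is possible for Lipschitz functions. For Nagata
dimension, quasisymmetric invariance is a theorem of [LS].

We turn to products.

\begin{Th}\label{prod}
(a) There is a numerical constant $C$ such that, for all metric spaces
$M_1,\dots,M_k$ and all $1\le p\le\infty$,
$$
\lambda\bigl(\oplus_p\{M_i\}_{i\le k}\bigr)\le Ck\max_i\lambda(M_i)^2 .
$$
(b) Let $k,K\ge2$ be integers and $N:=K^k$. There are finite metric spaces
$M_1,\dots,M_k$ with
$$
\max_i\lambda(M_i)\le240N,\qquad
\lambda\bigl(\oplus_\infty\{M_i\}_{i\le k}\bigr)\ge\frac{N^{2-1/k}}{9k}.
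$$
\end{Th}

Thus a product of two spaces can already raise the extension constant to the
power $3/2$, and no exponent below $2$ works in (a) for all $k$.

Next we recall the sufficient condition of [BB1, Definition 2.19].

\begin{D}
A metric space $X$ is of pointwise homogeneous type if it carries Borel
measures $\mu_m$, $m\in X$, and constants $C,D$ such that, for all
$m,m'\in X$ and $R>0$,
\begin{gather*}
0<\mu_m(B_{2R}(m))\le D\,\mu_m(B_R(m))<\infty,\\
|\mu_m-\mu_{m'}|(B_R(m))\le C\,\frac{\mu_m(B_R(m))}{R}\,d(m,m').
\end{gather*}
\end{D}

By [BB1, Theorem 2.21], every such space has finite $\lambda$. Theorem
\ref{main} now shows that it also has finite $\lambda^*$; compare [BB3, Problem
1.3]. The following converse holds.

\begin{Th}\label{homog}
A separable metric space $M$ has $\LE$ if and only if $M\oplus_\infty\R$ is of
pointwise homogeneous type. The measures can then be chosen with
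$\mu_m(B_R(m))=R^2$ and $C=26\,\sigma(M)$.
\end{Th}

For amenable groups the characterization becomes an isoperimetric one. Let $G$
carry the left-invariant word metric of a finite symmetric generating set, and
let $V_n:=B[1,n]$.

\begin{Th}\label{group}
For a finitely generated amenable group $G$ the following are equivalent.
\begin{itemize}
\item[(a)] $G\in\LE$.
\item[(b)] For some $C$ and every $n\ge1$ there is a finite nonempty
$A\subset G$ with $\diam A\le Cn$ and $|AV_1\setminus A|\le C|A|/n$.
\item[(c)] For some $C$ and every $n\ge1$ there is a finite nonempty
$A\subset G$ with $\diam A\le Cn$ and $|AV_n|\le C|A|$.
\end{itemize}
\end{Th}

In the language of [T], the implication (b)$\Rightarrow$(c) turns controlled
F\o lner sets into controlled F\o lner pairs.

\section{Examples}

{\bf 3.1. Sharpness of Theorem \ref{ineq}.} Below, $\asymp$ denotes equivalence
up to numerical constants.

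\noindent{\bf A.} One has $\sigma(l_2^n)\asymp\sqrt n$ [CCGGP] and
$\pi(l_2^n)\asymp n$ [LN2]. So the square in $\pi\le128\sigma^2$ is needed.

\noindent{\bf B.} One has $\sigma(l_\infty^n)\asymp\sqrt n$ [N], while
$\lambda(l_\infty^n)\ge c\sqrt n$ by [BB1, Theorem 2.17]. So $\lambda$ can be
comparable to $\sigma$.

\noindent{\bf C.} Take a finite cubic graph of girth $g\ge8$. Let $Y_g$ be its
vertex set, with the graph metric truncated at $g$. A subset of diameter at
most $g/4$ spans a forest. Hence every $g/4$-bounded partition cuts at least a
third of the edges, and $\sigma(Y_g)\ge g/12$. Now apply Proposition \ref{glue}
below, with the partition into points for $r\le\sqrt g$ and the trivial
partition for $r>\sqrt g$. It gives $\lambda(Y_g)\le120\sqrt g$. Together with
(\ref{i1}), this shows $\lambda(Y_g)\asymp\sqrt{\sigma(Y_g)}\asymp\sqrt g$.

\medskip\noindent
{\bf 3.2. Nonpositive curvature.} It is asked in [BB1, Section 4] whether
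complete simply connected spaces of nonpositive curvature have finite
$\lambda$. Hilbert space does not, and the answer is negative already in
dimension two.

Give the edges of the graph above the length $2\pi/g$ and form the Euclidean
cone; such cones were used in [Ko]. The cone is a two-dimensional CAT(0) space
[BH, II.3.14]. Its sphere of radius one about the apex contains a rescaled copy
of $Y_g$, with distortion bounded independently of $g$. Glue a sequence of
these cones, with $g\to\infty$, at their apexes. The result is a complete
two-dimensional CAT(0) space with $\lambda=\infty$. By Theorem \ref{main} it
fails $\LE$.

\medskip\noindent
{\bf 3.3. Uniform lattices.} Conjecture 2.18 of [BB1] predicts $\LE$ for
lattices in which all balls of a given radius have comparable cardinality. This
would include all finitely generated groups. It fails for $\Z\wr\Z$, for an
elementary reason.

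Consider the elements with the cursor at $0$ and with lamps supported in
$\{0,\dots,n-1\}$ and taking values in $n\Z$. The word length of such an
element lies between the $l_1$ norm of its lamps and three times that norm. So
$\Z\wr\Z$ contains uniformly bi-Lipschitz copies of rescalings of
$\Z^n\subset l_1^n$. These have $\lambda\ge c\sqrt n$ by [BB1, Section 3.1].
For amenable groups, Theorem \ref{group} gives the correct replacement for the
conjecture.

\medskip\noindent
{\bf 3.4. Infinite Nagata dimension.} The space of [AM] has finite $\sigma$ and
infinite Nagata dimension. By Theorem \ref{main} it also has padded partitions
and the universal extension property. Neither of these properties therefore
implies finite Nagata dimension.

\section{Open Problems}

(a) What is the least exponent $q$ with $\lambda^*(M)\le C\lambda(M)^q$ for all
$M$? Theorem \ref{ineq} gives $q\le4$.

\noindent(b) What is the optimal exponent in Theorem \ref{prod}(a) for two
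factors? It lies between $3/2$ and $2$.

\noindent(c) Does every CAT(0) space of bounded geometry have $\LE$?

\noindent(d) Our results determine $\lambda(M)$ only up to a power. In
particular they do not give the order of growth of $\lambda(l_2^n)$ or of
$\lambda(l_1^n)$. What are these orders?

\section{Proof of Theorem \ref{ineq}}

{\bf 5.1. Three tools.} The first is a form of the finiteness property
[BB1, Corollary 2.2].

\begin{Lm}\label{fin}
Let $S\subset X$. If $\lambda(S\cap F,F)\le A$ for every finite $F\subset X$
meeting $S$, then $\lambda(S,X)\le A$.
\end{Lm}
{\bf Proof.} Fix $s_0\in S$ and $\varepsilon>0$. For each finite $F\ni s_0$
choose $E_F\in Ext(S\cap F,F)$ of norm at most $A+\varepsilon$. Take an
ultrafilter on the family of these sets $F$ that contains $\{F:x\in F\}$ for
every $x\in X$. Define $Ef(x)$ as the limit of $E_F(f|_{S\cap F})(x)$ along it.
The limit exists, because these numbers differ from $f(s_0)$ by at most
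$(A+\varepsilon)|f|_{Lip(S)}\,d(x,s_0)$. Linearity, the extension property and
the norm bound all pass to the limit.\qed

The second tool is the standard correlated sampling procedure; compare [KT].

\begin{Lm}\label{round}
Let $F$ and $I$ be finite sets, and let $w_x:I\to[0,\infty)$, $x\in F$, be
nonzero vectors. There is a random map $\iota:F\to I$ with $w_x(\iota(x))>0$
for all $x$ such that, for every nonempty $A\subset F$,
\begin{equation}\label{r1}
\Prob(\iota\text{ is constant on }A)\ge
\frac{\|\min_{x\in A}w_x\|}{\|\max_{x\in A}w_x\|}.
\end{equation}
In particular,
\begin{equation}\label{r2}
\Prob(\iota(x)\ne\iota(y))\le\|w_x-w_y\|/\|w_x\| .
\end{equation}
\end{Lm}
{\bf Proof.} Let $H$ exceed all the entries. Choose independent uniform points
$(i_n,t_n)$, $n\ge1$, in $I\times[0,H]$. Put $\iota(x):=i_n$ for the first $n$
with $t_n<w_x(i_n)$.

The first point that falls under the graph of $\max_A w_x$ is uniformly
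distributed under that graph. If it also falls under the graph of $\min_Aw_x$,
then every $x\in A$ selects it. This proves (\ref{r1}). Taking $A=\{x,y\}$
gives (\ref{r2}).\qed

The fibres of $\iota$ form a random partition of $F$. We call it the partition
{\em generated} by the vectors $w_x$.

The third tool is a version of the Lee--Naor construction [LN1].

\begin{Prop}\label{glue}
Let $F$ be a finite metric space, $\emptyset\ne S\subset F$ and $a\ge1$.
Suppose that for every $r>0$ the set $N_r:=\{x\in F:\dist(x,S)\le4r\}$ has an
$R$-bounded random partition that separates any $x,y$ with probability at most
$\tau\,d(x,y)$, where $R=R(r)$ and $\tau=\tau(r)$ satisfy
$$
R\le ar,\qquad \tau\,(R+r)\le a .
$$
Then $\lambda(S,F)\le120a$.
\end{Prop}
{\bf Proof.} Write $\delta(x):=\dist(x,S)$, and let $p(x)\in S$ be a nearest
point to $x$. Let $|f|_{Lip(S)}\le1$ and $A:=9a$.

Fix $r=2^j$. To each block $B$ of the partition of $N_r$ assign a point
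$s(B)\in S$ nearest to $B$. Then $d(x,s(B))\le R+4r$ for all $x\in B$. Let
$T_jf(x)$ be the expectation of $f(s(B))$, where $B$ is the block of $x$. For
$x,y\in N_r$ we obtain
\begin{align*}
|T_jf(x)-f(p(x))|&\le R+8r\le A2^j,\\
|T_jf(x)-T_jf(y)|&\le\bigl(\tau(2R+8r)+1\bigr)d(x,y)\le A\,d(x,y).
\end{align*}
Define a linear extension operator by $Ef:=f$ on $S$ and
$$
Ef(x):=\sum_j\chi_j(\delta(x))\,T_jf(x),\qquad x\notin S .
$$
Then $|Ef(x)-f(p(x))|\le2A\delta(x)$ for all $x$.

Let $\delta(y)\le\delta(x)$. If $d(x,y)\ge\delta(x)/2$, then
$$
|Ef(x)-Ef(y)|\le4A\delta(x)+2\delta(x)+d(x,y)\le13A\,d(x,y).
$$
Otherwise $\delta(y)>\delta(x)/2$. The indices that occur in $Ef(x)$ or in
$Ef(y)$ then satisfy $\delta(x)/4<2^j<2\delta(x)$. There are at most three of
them, and $x,y\in N_{2^j}$ for each. We have
\begin{multline*}
Ef(x)-Ef(y)=\sum_j\bigl(\chi_j(\delta(x))-\chi_j(\delta(y))\bigr)
\bigl(T_jf(x)-f(p(x))\bigr)\\
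+\sum_j\chi_j(\delta(y))\bigl(T_jf(x)-T_jf(y)\bigr),
\end{multline*}
and this is at most $(6A+A)\,d(x,y)$ in absolute value. Hence
$\|E\|\le13A\le120a$.\qed

\noindent
{\bf 5.2. From operators to partitions.} We prove (\ref{i1}), beginning with a
lemma that will be used again in Section 7.

\begin{Lm}\label{kernel}
Let $F$ be a finite metric space, and let $S$ be a maximal subset of $F$ with
mutual distances at least $r$. Let $E\in Ext(S,F)$ and $L\ge\max(1,\|E\|)$.
Write $Ef(x)=\langle\mu_x,f\rangle=\sum_{s\in S}\mu_x(s)f(s)$. Then
\begin{equation}\label{k1}
\|\mu_x-\mu_y\|\le 2L\,d(x,y)/r,\qquad\|\mu_x\|\le3L,
\end{equation}
and, for every function $h$ on $F$,
\begin{equation}\label{k2}
|\langle\mu_x,h\rangle-h(x)|\le2Lr\,|h|_{Lip(F)} .
\end{equation}
\end{Lm}
{\bf Proof.} The function $f:=\frac r2\operatorname{sign}(\mu_x-\mu_y)$ is
$1$-Lipschitz on $S$, and $Ef(x)-Ef(y)=\frac r2\|\mu_x-\mu_y\|$. This gives the
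first inequality.

By maximality there is $s\in S$ with $d(x,s)<r$, and $\mu_s$ is the unit mass
at $s$. So $\|\mu_x\|\le1+2L\le3L$. Finally, $E(h|_S)-h$ vanishes at $s$ and
has Lipschitz constant at most $2L|h|_{Lip(F)}$. This gives (\ref{k2}).\qed

Let $L>\lambda(M)$, let $F\subset M$ be finite, and let $R>0$. Apply Lemma
\ref{kernel} with $r:=R/(8L)$ and an operator of norm at most $L$. Put
$$
\varphi_x(s):=(1-2d(x,s)/R)_+,\qquad w_x(s):=|\mu_x(s)|\,\varphi_x(s).
$$
By (\ref{k2}),
$$
\|w_x\|\ge\langle\mu_x,\varphi_x\rangle\ge1-4Lr/R=1/2 .
$$
By (\ref{k1}),
$$
\|w_x-w_y\|\le\|\mu_x-\mu_y\|+\|\mu_y\|\,\frac{2d(x,y)}R
\le(16L^2+6L)\frac{d(x,y)}R\le22L^2\,\frac{d(x,y)}R .
$$
The vector $w_x$ is supported in $B[x,R/2]$, so the generated partition is
$R$-bounded. By (\ref{r2}) it separates $x$ and $y$ with probability at most
$44L^2d(x,y)/R$. This proves (\ref{i1}).

\medskip\noindent
{\bf 5.3. From pairs to balls.} We prove (\ref{i2}). The inequality
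$\kappa\le4\sigma$ follows by using Definition \ref{moduli}(a) at the scale
$4\sigma r$. It remains to bound $\pi$ in terms of $\kappa:=\kappa(M)$.

Fix a finite $F\subset M$ and $r>0$. All balls below are taken in $F$. Put
$$
r_1:=2r,\qquad r_2:=\kappa r_1 .
$$
For $i=1,2$ take the random partition of Definition \ref{moduli}(b) at the
scale $r_i$, and mark one point in each block. Let $K_i(x,s)$ be the
probability that the marked point of the block of $x$ is $s$. Then
$K_i(x,\cdot)$ is a probability vector supported in $B[x,\kappa r_i]$, and
\begin{equation}\label{over}
\sum_s\min\bigl(K_i(x,s),K_i(y,s)\bigr)\ge\frac34
\qquad\text{if } d(x,y)\le r_i .
\end{equation}
Consider the composition
$$
K(y,s):=\sum_aK_1(y,a)K_2(a,s).
$$
The probability vector $K(y,\cdot)$ is supported in $B[y,4\kappa^2r]$. The
point of composing is that the overlap now holds for a whole ball at once.

\begin{Lm}\label{key}
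For every $x\in F$,
$$
\sum_s\ \min_{y\in B[x,2r]}K(y,s)\ge\frac12 .
$$
\end{Lm}
{\bf Proof.} Put $m(a,s):=\min(K_2(a,s),K_2(x,s))$. Let $y\in B[x,r_1]$. By
(\ref{over}),
$$
\sum_a\bigl(K_1(x,a)-K_1(y,a)\bigr)_+\le\frac14 .
$$
Since $0\le m(a,s)\le K_2(x,s)$, it follows that
$$
K(y,s)\ge\sum_aK_1(y,a)\,m(a,s)\ge\sum_aK_1(x,a)\,m(a,s)-\frac14K_2(x,s).
$$
The right-hand side does not depend on $y$. If $K_1(x,a)>0$, then
$d(x,a)\le r_2$, and so $\sum_sm(a,s)\ge3/4$ by (\ref{over}). The sum of the
right-hand side over $s$ is therefore at least $3/4-1/4$.\qed

Now put
$$
w_y(s):=\min_{z\in B[y,r]}K(z,s).
$$
If $y\in B[x,r]$, then $x\in B[y,r]\subset B[x,2r]$. Hence
$$
\min_{z\in B[x,2r]}K(z,s)\le w_y(s)\le K(x,s).
$$
By Lemma \ref{key}, the vectors $w_y$ are nonzero and
$$
\Bigl\|\min_{y\in B[x,r]}w_y\Bigr\|\ge\frac12,\qquad
\Bigl\|\max_{y\in B[x,r]}w_y\Bigr\|\le1 .
$$
By (\ref{r1}), the generated partition keeps $B[x,r]$ in one block with
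probability at least $1/2$. It is $8\kappa^2r$-bounded, because $w_y$ is
supported in $B[y,4\kappa^2r]$. Thus $\pi(M)\le8\kappa^2$.

\medskip\noindent
{\bf 5.4. From partitions to operators.} We prove (\ref{i3}). Proposition
\ref{glue} with $R=r$, $\tau=\sigma(M)/r$ and $a=2\sigma(M)$, followed by Lemma
\ref{fin}, gives $\lambda(M)\le240\sigma(M)$. The inequality
$\lambda\le\lambda^*$ is trivial.

For the last inequality, Lemma \ref{fin} allows us to assume that $S\subset M$
is contained in a finite metric space $F$. Write $\pi:=\pi(M)$ and fix $r>0$.
Take the random partition $P$ of $S$ from Definition \ref{moduli}(c) at the
scale $9r$. For $x\in N_r$ and a block $B$ put
$$
u_x(B):=\min\bigl\{r,\ (\dist(x,S\setminus B)-\dist(x,S))_+\bigr\},
\qquad\dist(x,\emptyset):=\infty .
$$
This is a $2$-Lipschitz function of $x$. For a given $P$ it is nonzero for at
most one block, which must contain a nearest point $p(x)\in S$. If that block
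contains $S\cap B[p(x),9r]$, then $\dist(x,S\setminus B)\ge5r$ and
$u_x(B)=r$.

On the finite set of pairs $(P,B)$ with $B\in P$ define
$w_x(P,B):=\Prob(P)\,u_x(B)$. The observations above give
$$
\|w_x\|\ge r/2,\qquad\|w_x-w_y\|\le4\,d(x,y).
$$
The generated partition of $N_r$ thus separates $x,y$ with probability at most
$8d(x,y)/r$. It is $17\pi r$-bounded, since $u_x(B)>0$ implies
$\dist(x,B)\le4r$, and $\diam B\le9\pi r$. Proposition \ref{glue} applies with
$a=144\pi$. The proof of Theorem \ref{ineq} is complete.\qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{stab}}

{\bf 6.1. Unions.} By Theorem \ref{ineq}, the five invariants in Theorem
\ref{main} are finite simultaneously. Their finiteness clearly implies $\LE$.
For the converse we need the following lemma.

\begin{Lm}\label{union}
If $M=M_1\cup M_2$, then $\lambda^*(M)\le7\lambda^*(M_1)\lambda^*(M_2)$.
Consequently a finite union of subspaces with finite $\lambda$ has finite
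$\lambda$.
\end{Lm}
{\bf Proof.} Let $S\subset M$ and $X\supset S$. We may assume that both sets
$S_i:=S\cap M_i$ are nonempty. Take $E_i\in Ext(S_i,X)$ with $\|E_i\|\le A_i$,
where $A_i\ge1$. Given $f$ with $|f|_{Lip(S)}\le1$, put
$$
g:=f-E_1(f|_{S_1})\ \text{ on }S,\qquad u:=E_2(g|_{S_2}),\qquad
\ell:=2A_1A_2 .
$$
Both $g$ and $u$ are $\ell$-Lipschitz, and $g=0$ on $S_1$. With
$\delta_i:=\dist(\cdot,S_i)$, this gives $|u|\le2\ell(\delta_1+\delta_2)$.

Let $\theta:=\delta_1/(\delta_1+\delta_2)$, with $\theta:=0$ where the
denominator vanishes. At such points $u=0$. At other points $x,y$ one has
$$
|\theta(x)-\theta(y)|\le\frac{d(x,y)}{\delta_1(x)+\delta_2(x)} .
$$
It follows that $\theta u$ is $3\ell$-Lipschitz. Moreover $\theta u=g$ on $S$.
Hence $f\mapsto E_1(f|_{S_1})+\theta u$ is a linear extension operator of norm
at most $7A_1A_2$. The last assertion follows from Theorem \ref{ineq}.\qed

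\noindent
{\bf 6.2. Proof of Theorem \ref{main}.} Assume that $\lambda(M)=\infty$. We
find one subset $S$ with $Ext(S,M)=\emptyset$.

We construct sets $M=U_0\supset U_1\supset\cdots$ with $\lambda(U_j)=\infty$,
finite sets $S_j\subset U_{j-1}$, and points $s_j\in S_j$. Suppose that
$U_{j-1}$ and $S_1,\dots,S_{j-1}$ have been chosen, and let
$n_j:=|S_1\cup\dots\cup S_{j-1}|$. By Lemma \ref{fin} there is a finite
$S_j\subset U_{j-1}$ with
\begin{equation}\label{bad}
\lambda(S_j,M)\ge\lambda(S_j,U_{j-1})\ge2j\,3^{n_j}.
\end{equation}
The set $U_{j-1}$ is the union of the finitely many Voronoi cells
$$
\{x\in U_{j-1}:\ d(x,s)=\dist(x,S_j)\},\qquad s\in S_j .
$$
By Lemma \ref{union}, one of them has infinite $\lambda$. Call it $U_j$, and
call its centre $s_j$.

Put $S:=\bigcup_jS_j$. We claim that $\lambda(S_j,S)\le2\cdot3^{n_j}$. First
extend $f\in Lip(S_j)$ to $\bigcup_{i>j}S_i\subset U_j$ by the constant
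$f(s_j)$. For $x\in U_j$ and $s\in S_j$ we have $d(s,s_j)\le2d(s,x)$. So this
step is well defined and at most doubles the Lipschitz constant.

At most $n_j$ points remain, and we add them one at a time. Let $A$ be the
current domain and $y$ the new point. If $\dist(y,A)=0$, extend by continuity.
Otherwise fix $a\in A$ with $d(y,a)\le2\dist(y,A)$ and put $f(y):=f(a)$. Since
$d(a,a')\le3d(y,a')$ for all $a'\in A$, each step at most triples the Lipschitz
constant. All the steps are linear in $f$, and the claim follows.

If $E\in Ext(S,M)$, then $\lambda(S_j,M)\le2\cdot3^{n_j}\|E\|$. By (\ref{bad})
this gives $\|E\|\ge j$ for every $j$, which is impossible. Theorem \ref{main}
is proved.\qed

Corollary \ref{stab}(a) now follows from Lemma \ref{union}.

\medskip\noindent
{\bf 6.3. Quasisymmetric maps.} The next lemma lets the scale of a partition
vary from point to point. It will also give Theorem \ref{homog}.

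\begin{Lm}\label{W}
Let $Q$ be a finite or countable dense subset of $M$, and let
$\sigma:=\sigma(M)<\infty$. There are nonnegative vectors $W(x,t)\in l_1(Q)$,
for $x\in M$ and $t\ge0$, such that $W(x,t)$ is supported in $B[x,t]$ and
$$
\|W(x,t)\|=t,\qquad\|W(x,t)-W(y,t')\|\le8\sigma\,d(x,y)+5|t-t'| .
$$
\end{Lm}
{\bf Proof.} The $R$-bounded equivalence relations on $Q$ form a compact
metrizable space, in which the event that two given points are separated is
open and closed. Take the random partitions of Definition \ref{moduli}(a) on an
exhaustion of $Q$ by finite sets, complete them by one-point blocks, and pass
to a weak limit. This gives an $R$-bounded random partition of $Q$ with the
same separation bound.

Enumerate $Q$. For $R=2^{j-1}$ and $x\in Q$, let $q^j_x$ be the law of the
first point of the block of $x$. It is supported in $B[x,2^{j-1}]$, and
$$
\|q^j_x-q^j_y\|\le4\sigma2^{-j}d(x,y).
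$$
Extend $x\mapsto q^j_x$ to $M$ by continuity; both properties persist. Put
$$
W(x,0):=0,\qquad W(x,t):=t\sum_j\chi_j(t)\,q^j_x\quad(t>0).
$$
Only indices with $2^{j-1}<t<2^{j+1}$ contribute. This gives the statement on
the support and the Lipschitz bound in $x$. For $2^j<t<2^{j+1}$, the derivative
in $t$ has norm at most $1+2t2^{-j}\le5$.\qed

\noindent
{\bf Proof of Corollary \ref{stab}(b).} Let $d$ and $d'$ be metrics on $M$ such
that the identity $(M,d')\to(M,d)$ is quasisymmetric with control function
$\eta$. Assume that $\sigma:=\sigma(M,d)<\infty$. Choose $\delta\in(0,1)$ with
$22\sigma\,\eta(2\delta)\le1/4$. We show that $\kappa(M,d')\le2/\delta$, which
suffices by Theorem \ref{main}.

Fix a finite $F\subset M$ and $r>0$, and put $R:=r/\delta$. If the
$d'$-diameter of $F$ is at most $R$, use the trivial partition. Otherwise
define
$$
\rho(x):=\min\bigl\{\max(d(x,u),d(x,v)):\ u,v\in F,\ d'(u,v)>R\bigr\}.
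$$
This function is positive and $1$-Lipschitz with respect to $d$. It has two
further properties.
\begin{itemize}
\item[(i)] If $s\in F$ and $d(x,s)<\rho(x)$, then $d'(x,s)\le R$. Otherwise the
pair $x,s$ would contradict the definition of $\rho(x)$.
\item[(ii)] If $d'(x,y)\le r$, then $d(x,y)\le\eta(2\delta)\rho(x)$. Indeed,
one point $z$ of a minimizing pair has $d'(x,z)>R/2$ and $d(x,z)\le\rho(x)$,
and then $d'(x,y)\le2\delta\,d'(x,z)$.
\end{itemize}
Apply Lemma \ref{W} to $(F,d)$ and put $w_x:=W(x,\rho(x)/2)$. Then
$\|w_x\|=\rho(x)/2$ and $\|w_x-w_y\|\le11\sigma\,d(x,y)$. By (i), the generated
partition is $2R$-bounded with respect to $d'$. By (ii) and (\ref{r2}), it
separates points with $d'(x,y)\le r$ with probability at most
$22\sigma\,\eta(2\delta)\le1/4$.\qed

\section{Proof of Theorem \ref{prod}}

{\bf 7.1. The upper bound.} A finite subset of the product lies in a product of
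finite sets $F_i\subset M_i$. Take $Rk^{-1/p}$-bounded random partitions of the
$F_i$ as in Definition \ref{moduli}(a). Their product is $R$-bounded. It
separates $x$ and $y$ with probability at most
$$
\frac{k^{1/p}}R\sum_i\sigma(M_i)\,d_i(x_i,y_i)\le
k\max_i\sigma(M_i)\,\frac{d(x,y)}R .
$$
Part (a) now follows from (\ref{i1}) and (\ref{i3}).

\medskip\noindent
{\bf 7.2. The construction.} We build a tower of graphs in which the edges
available at each level depend on the position at the level below. Twisted
extensions of graphs were used for the $0$-extension problem in [ST]. The
telescoping of traces in Section 7.4 follows the pattern of Enflo's
argument [E]. Put
$$
\Delta:=N^2=K^{2k},\qquad J:=2k,\qquad\varepsilon_j:=K^j\quad(j\in\Z).
$$
Let $G_0$ be the trivial group. For $1\le j\le J$, let $G_j$ be a finite group
generated by distinct involutions
$$
a_j(p,i),\qquad p\in G_{j-1},\quad1\le i\le\Delta,
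$$
whose Cayley graph has girth greater than $2\Delta+2$. Such a group exists
because a free product of finitely many copies of $\Z/2\Z$ is residually
finite. Let $\rho_j$ be the word metric of $G_j$.

Put $X:=G_1\times\dots\times G_J$, and set $x_0:=1$ for $x\in X$. An {\em edge
of level $j$} joins $x$ to the point obtained by replacing $x_j$ with
$x_j\,a_j(x_{j-1},i)$. Each point lies on exactly $\Delta$ edges of each level.

Let $n_j(x,y)$ be the least number of edges of level at least $j$ on a path
from $x$ to $y$, or $\infty$ if there is no path. Define pseudometrics
$$
d_j:=\varepsilon_j\min(n_j,\Delta),\qquad
D_i:=\max_{j\equiv i\ ({\rm mod}\ k)}d_j,\qquad D:=\max_{1\le j\le J}d_j .
$$
Then $D$ is a metric, and an edge of level $j$ has $D$-length at most
$\varepsilon_j$. For $1\le i\le k$, let $M_i$ be the metric space obtained from
$(X,D_i)$ by identifying points at distance zero. The diagonal map embeds
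$(X,D)$ isometrically in $\oplus_\infty\{M_i\}$.

\medskip\noindent
{\bf 7.3. The factors.} For every integer $j\equiv i\pmod k$, the space $M_i$
has a partition whose blocks have diameter at most $N\varepsilon_j$ and mutual
distances at least $\varepsilon_j$.

For $j\le0$ take the partition into points, and for $j>J$ the trivial
partition. For $1\le j\le J$ take the classes of the relation $d_j=0$. Within
one class, $d_l=0$ for $l\ge j$, while
$d_l\le\Delta\varepsilon_{j-k}=N\varepsilon_j$ for $l\le j-k$. The same bound
covers the case $j>J$.

Given $r>0$, choose such a $j$ with $r/N<\varepsilon_j\le r$. Then Proposition
\ref{glue} applies with $R=N\varepsilon_j$, $\tau=1/\varepsilon_j$ and $a=2N$.
Hence $\lambda(M_i)\le240N$.

\medskip\noindent
{\bf 7.4. The product.} Let $S$ be a maximal subset of $(X,D)$ with mutual
distances at least $r:=\Delta$. Let $E\in Ext(S,X)$ and $L:=\max(1,\|E\|)$, and
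let $\mu_x$ be as in Lemma \ref{kernel}. It suffices to prove that
$L\ge\Delta/(9kK)$.

Put $\varphi(t):=(1-t/\Delta)_+$ and
$$
h_0:=0,\qquad h_j(x,y):=\varphi(\rho_j(x_j,y_j)),\qquad
\Pi_j:=h_jh_{j+1}\cdots h_J,\qquad\Pi_{J+1}:=1 .
$$
With $x$ uniformly distributed in $X$, define the traces
$$
\beta_j:=\Av\,\langle\mu_x,\Pi_j(x,\cdot)\rangle,\qquad0\le j\le J .
$$
Clearly $\beta_0=0$. The function $\Pi_J(x,\cdot)=h_J(x,\cdot)$ takes values in
$[0,1]$ and equals $1$ at $x$. It is constant along edges of level below $J$
and changes by at most $1/\Delta$ along edges of level $J$. So its Lipschitz
constant is at most $1/(\Delta\varepsilon_J)=\Delta^{-2}$, and (\ref{k2}) gives
\begin{equation}\label{top}
\beta_J\ge1-2L/\Delta .
\end{equation}

\begin{Lm}\label{step}
For $1\le j\le J$ one has $|\beta_j-\beta_{j-1}|\le4LK/\Delta$.
\end{Lm}
{\bf Proof.} Let $e=(x,x')$ be an oriented edge of level $j$, and let $\bar e$
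be its reverse. For $v\in G_j$ put
$$
g_e(v):=\operatorname{sign}\bigl(\rho_j(v,x'_j)-\rho_j(v,x_j)\bigr)\,
\varphi\bigl(\min(\rho_j(v,x_j),\rho_j(v,x'_j))\bigr).
$$
The girth assumption has two consequences.
\begin{itemize}
\item[(i)] The function $g_e$ changes by at most $1/\Delta$ along every edge of
the Cayley graph other than $\{x_j,x'_j\}$. Indeed, within distance $\Delta$ of
that edge the sign is never zero, and it changes only across that edge.
Farther away, $g_e$ vanishes.
\item[(ii)] For fixed $x$ and $v$, we have $g_e(v)=\varphi(\rho_j(v,x_j))$ for
all but at most one of the $\Delta$ edges of level $j$ leaving $x$. Indeed, if
$\rho_j(v,x_j)\le\Delta$, then all neighbours of $x_j$ except at most one are
farther from $v$ than $x_j$ is. Otherwise both sides vanish.
\end{itemize}
Define
$$
f_e(y):=\bigl(1-h_{j-1}(x,y)\bigr)\,g_e(y_j)\,\Pi_{j+1}(x,y).
$$
Then $|f_e|\le1$. Also $f_{\bar e}=-f_e$, because $x$ and $x'$ differ only in
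the $j$-th coordinate. We claim that
\begin{equation}\label{lip}
|f_e|_{Lip(S)}\le\frac2{\Delta\varepsilon_{j-1}} .
\end{equation}
For $j=1$ this holds because distances in $S$ are at least $\Delta$.

Let $j\ge2$. The function $f_e$ is constant along edges of level below $j-1$.
Along any other edge $(y,y')$ only one of its factors changes. By (i), the
change is at most $1/\Delta$, unless the edge has level $j$ and
$\{y_j,y'_j\}=\{x_j,x'_j\}$. In that case the edges $(y,y')$ and $(x,x')$ use
the same generator of $G_j$. This forces $y_{j-1}=y'_{j-1}=x_{j-1}$, so the
first factor of $f_e$ vanishes at both $y$ and $y'$. Consequently, for all
$y,y'\in X$,
$$
|f_e(y)-f_e(y')|\le\min\Bigl(2,\frac{n_{j-1}(y,y')}\Delta\Bigr)
\le\frac{2\,d_{j-1}(y,y')}{\Delta\varepsilon_{j-1}} .
$$
This proves (\ref{lip}).

Since $D(x,x')\le\varepsilon_j$, we obtain
$|\langle\mu_x-\mu_{x'},f_e\rangle|\le2LK/\Delta$. Now let $e$ be uniformly
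distributed among the oriented edges of level $j$. Reversal preserves this
distribution and changes the sign of $f_e$. Therefore
$$
\bigl|\Av\,\langle\mu_x,f_e\rangle\bigr|
=\frac12\bigl|\Av\,\langle\mu_x-\mu_{x'},f_e\rangle\bigr|\le\frac{LK}\Delta .
$$
By (ii), the average of $f_e$ over the edges of level $j$ leaving $x$ differs
uniformly by at most $2/\Delta$ from the function
$(1-h_{j-1})h_j\Pi_{j+1}=\Pi_j-\Pi_{j-1}$, evaluated at $(x,\cdot)$. As
$\|\mu_x\|\le3L$ and $K\ge2$, we conclude that
$$
|\beta_j-\beta_{j-1}|\le\frac{LK}\Delta+\frac{6L}\Delta\le\frac{4LK}\Delta .
$$
\qed

Summing over $j$ and using (\ref{top}), we get
$$
1\le\frac{2L}\Delta+\frac{8kLK}\Delta\le\frac{9kLK}\Delta .
$$
Since $\Delta/K=N^{2-1/k}$, Theorem \ref{prod}(b) follows.\qed

\section{Proofs of Theorems \ref{homog} and \ref{group}}

{\bf Proof of Theorem \ref{homog}.} If $M\oplus_\infty\R$ is of pointwise
homogeneous type, then its constant $\lambda$ is finite by [BB1, Theorem 2.21].
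The same is then true of its subspace $M$.

Conversely, let $M\in\LE$. By Theorem \ref{main}, $\sigma:=\sigma(M)<\infty$.
Take $Q$ and $W$ from Lemma \ref{W}. For $m=(x,h)\in M\times\R$ define
$$
\mu_m(A):=\int_\R\ \sum_{q\in Q}W(x,|u-h|)(q)\,{\bf 1}_A(q,u)\,du .
$$
This measure is carried by the points $(q,u)$ with $d(x,q)\le|u-h|$. Hence
$$
\mu_m(B_R(m))=\int_{-R}^R|t|\,dt=R^2 ,
$$
which gives the doubling condition with $D=4$. For $m'=(x',h')$, Lemma \ref{W}
yields
\begin{align*}
|\mu_m-\mu_{m'}|(B_R(m))
&\le\int_{h-R}^{h+R}\bigl\|W(x,|u-h|)-W(x',|u-h'|)\bigr\|\,du\\
&\le2R\,(8\sigma+5)\,d(m,m')
\le26\sigma\,\frac{\mu_m(B_R(m))}R\,d(m,m').
\end{align*}
This is the second condition, with $C=26\sigma$.\qed

\noindent
{\bf Proof of Theorem \ref{group}.} (a)$\Rightarrow$(c). By Theorem \ref{main},
$\pi:=\pi(G)<\infty$. By amenability there is a finite nonempty $\Phi$ such
that $F:=\Phi V_n$ has at most $\frac32|\Phi|$ elements. Take the random
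partition of $F$ from Definition \ref{moduli}(c) at the scale $n$.

Call $x\in\Phi$ {\em good} if $xV_n$ lies in one block. The expected number of
good points is at least $|\Phi|/2\ge|F|/3$. So in some realization there is a
block $B$ whose set $A$ of good points satisfies $|A|\ge|B|/3$. Then
$AV_n\subset B$. Hence $|AV_n|\le3|A|$ and $\diam A\le\pi n$.

(c)$\Rightarrow$(b). The sets $AV_{l+1}\setminus AV_l$, $0\le l<n$, are
disjoint subsets of $AV_n$. One of them has at most $C|A|/n$ elements. The
corresponding set $AV_l$ satisfies (b), with $C+2$ in place of $C$.

(b)$\Rightarrow$(a). We may assume $C\ge1$, and we show that
$\sigma(G)\le4C^2$. Fix a finite $F\subset G$ and $R>0$. If $R<C$, use the
partition into points. Otherwise take the set $A$ for $n:=\lfloor R/C\rfloor$,
and put
$$
w_x(s):={\bf 1}_A(s^{-1}x),\qquad x,s\in G .
$$
Then $\|w_x\|=|A|$. For every generator $a$,
$$
\|w_x-w_{xa}\|\le2|AV_1\setminus A|\le2C|A|/n .
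$$
Only finitely many indices $s$ occur for $x\in F$, so Lemma \ref{round}
applies. Each block of the generated partition lies in a left translate of $A$,
and hence has diameter at most $R$. By (\ref{r2}) and the triangle inequality,
$x$ and $y$ are separated with probability at most
$$
2C\,d(x,y)/n\le4C^2d(x,y)/R .
$$
Thus $\sigma(G)<\infty$, and $G\in\LE$ by Theorem \ref{main}.\qed

\begin{thebibliography}{CCGGP}

\bibitem[AM]{AM} R.~J.~Aliaga and R.~Medina, Nagata dimension, separation
modulus and stochastic embeddings into trees, arXiv:2611.15672.

\bibitem[Ba]{Ba} Y.~Bartal, Probabilistic approximation of metric spaces and
its algorithmic applications, Proc. 37th FOCS (1996), 184--193.

\bibitem[BB1]{BB1} A.~Brudnyi and Yu.~Brudnyi, Metric spaces with linear
extensions preserving Lipschitz condition, Amer. J. Math. 129 (2007), 217--314.
Statements are numbered as in arXiv:math/0404304.

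\bibitem[BB2]{BB2} A.~Brudnyi and Yu.~Brudnyi, A universal Lipschitz extension
property of Gromov hyperbolic spaces, arXiv:math/0601205.

\bibitem[BB3]{BB3} A.~Brudnyi and Yu.~Brudnyi, Extension of Lipschitz functions
defined on metric subspaces of homogeneous type, arXiv:math/0609535.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, Metric Spaces of Non-Positive
Curvature, Springer, 1999.

\bibitem[CCGGP]{CCGGP} M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha and
S.~Plotkin, Approximating a finite metric by a small number of tree metrics,
Proc. 39th FOCS (1998), 379--388.

\bibitem[E]{E} P.~Enflo, A counterexample to the approximation problem in
Banach spaces, Acta Math. 130 (1973), 309--317.

\bibitem[JL]{JL} W.~B.~Johnson and J.~Lindenstrauss, Extensions of Lipschitz
mappings into a Hilbert space, Contemp. Math. 26 (1984), 189--206.

\bibitem[JLS]{JLS} W.~B.~Johnson, J.~Lindenstrauss and G.~Schechtman,
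Extensions of Lipschitz maps into Banach spaces, Israel J. Math. 54 (1986),
129--138.

\bibitem[KT]{KT} J.~Kleinberg and \'E.~Tardos, Approximation algorithms for
classification problems with pairwise relationships, J. ACM 49 (2002),
616--639.

\bibitem[Ko]{Ko} T.~Kondo, CAT(0) spaces and expanders, Math. Z. 271 (2012),
343--355.

\bibitem[LS]{LS} U.~Lang and T.~Schlichenmaier, Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions, Int. Math. Res. Not. 2005,
no.~58, 3625--3655.

\bibitem[LN1]{LN1} J.~R.~Lee and A.~Naor, Extending Lipschitz functions via
random metric partitions, Invent. Math. 160 (2005), 59--95.

\bibitem[LN2]{LN2} J.~R.~Lee and A.~Naor, Metric decomposition, smooth
measures, and clustering, manuscript, 2003.

\bibitem[MN]{MN} M.~Mendel and A.~Naor, Spectral calculus and Lipschitz
extension for barycentric metric spaces, Anal. Geom. Metr. Spaces 1 (2013),
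163--199.

\bibitem[N]{N} A.~Naor, Extension, Separation and Isomorphic Reverse
Isoperimetry, Mem. Eur. Math. Soc., 2024.

\bibitem[NR]{NR} A.~Naor and Y.~Rabani, On Lipschitz extension from finite
subsets, Israel J. Math. 219 (2017), 115--161.

\bibitem[NS]{NS} A.~Naor and L.~Silberman, Poincar\'e inequalities, embeddings,
and wild groups, Compos. Math. 147 (2011), 1546--1572.

\bibitem[ST]{ST} R.~Schwartz and N.~Tur, The metric relaxation for
$0$-extension admits an $\Omega(\log^{2/3}k)$ gap, Proc. 53rd STOC (2021).

\bibitem[T]{T} R.~Tessera, Asymptotic isoperimetry on groups and uniform
embeddings into Banach spaces, Comment. Math. Helv. 86 (2011), 499--535.

\end{thebibliography}
\end{document}
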